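\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,times}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\qq}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\dfc}{\operatorname{def}}

\begin{document}

\title{The Bogomolov--Miyaoka--Yau inequality\\ for arithmetic surfaces}
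\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a stable curve of genus $g\geq 2$ over the integers of a number field of bounded degree, we bound the self-intersection of the dualising sheaf in terms of the discriminant of the field and the nodes of the fibres. Up to a factor $1+\eps$ and an additive constant, the bound is Miyaoka's bound for a fibred complex surface, with the same coefficients $2g-2$ and~$3$. This gives Parshin's conjectured inequality in bounded degree. We also obtain the arithmetic Arakelov inequality for abelian varieties, with the optimal coefficient~$g/2$. Both follow from a theorem that turns inequalities over complex curves into height inequalities without exceptional set. It rests on Vojta's inequality, of which a proof has just been announced.
\end{abstract}

\section{Introduction}

The objects of this paper are:
\begin{itemize}
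\item integers $g\geq2$ and $r\geq1$ and a real number $\eps>0$, which are fixed;
\item a number field $K$ of degree at most $r$, with discriminant $\Delta_K$;
\item a stable curve $X$ of genus $g$ over $O_K$, with smooth generic fibre.
\end{itemize}
Let $\omega^2$ be the Arakelov self-intersection of the relative dualising sheaf of~$X$. For a finite place $v$ of $K$, let $q_v$ be the size of the residue field and $\varpi_v$ a uniformiser. At a node $x$ of the geometric fibre over $v$, the surface $X$ has a local equation $u_1u_2=\varpi_v^{n_x}$. Put
\[
\delta_v=\sum_x n_x,\qquad \rho_v=\sum_x \frac1{n_x}\,.
\]

For a stable curve over a complex curve $C$ of positive genus, with the same notation, the orbifold form of the Bogomolov--Miyaoka--Yau inequality gives
\begin{equation}\label{geom}
\omega^2\leq(2g-2)(2g(C)-2)+\sum_{v\in C}\min(2g-2,\,3\rho_v)\,;
\end{equation}
see \cite{Mi,Tan,Vo88}. If each minimum is replaced by the larger number $3\delta_v$, this becomes the inequality $c_1^2\leq3c_2$ for the minimal resolution. Our aim is to obtain \eqref{geom} over number fields.

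We use one Diophantine input: Vojta's inequality for points of bounded degree, stated as Theorem~\ref{vojta}. It was conjectured in~\cite{Vo98}. A proof, with a Lean formalisation, was announced in December 2026~\cite{OAI}. That work is a preprint and we have not checked it. All arithmetic results below depend on it, and may also be read as consequences of Vojta's conjecture.

\begin{thm}\label{main}
There is a constant $c=c(g,r,\eps)$ such that for all $K$ and $X$ as above:
\[
\omega^2\leq(1+\eps)\Bigl((2g-2)\log|\Delta_K|+\sum_v\min(2g-2,\,3\rho_v)\log q_v\Bigr)+c\,.
\]
\end{thm}

Faltings's invariant $\delta_F$ is bounded from below in fixed genus. So, with $\sigma$ running over the complex embeddings of $K$, we have in particular:
\begin{equation}\label{parshin}
\omega^2\leq(3+\eps)\Bigl(\sum_v\delta_v\log q_v+\sum_\sigma\delta_F(X_\sigma)\Bigr)+(2g-2+\eps)\log|\Delta_K|+c\,.
\end{equation}
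An inequality of this shape was proposed by Parshin~\cite{Pa}; see also \cite{MB90,Vo88}. The literal translation of $c_1^2\leq 3c_2$, without error terms, is false~\cite{BMM}. Parshin's question also asks that $c$ be effective and grow linearly with $[K:\qq]$. We obtain neither of these two properties.

The same method gives the analogue of Arakelov's inequality. Let $h_F$ be the stable Faltings height.

\begin{thm}\label{arakelov}
For $g\geq1$ there is a constant $c=c(g,r,\eps)$ such that for every abelian variety $A$ of dimension $g$ over a number field $K$ of degree at most~$r$:
\[
[K:\qq]\,h_F(A)\leq\Bigl(\frac g2+\eps\Bigr)\Bigl(\log|\Delta_K|+\sum_{v\ \mathrm{bad}}\log q_v\Bigr)+c\,.
\]
\end{thm}

This is the generalised Szpiro conjecture~\cite{Hi} for the stable height, with the coefficient that Deligne found over function fields~\cite{De}.

Edixhoven, de Jong and Schepers~\cite{EJS} name these two arithmetic inequalities as long-standing open problems, and propose a more accessible height bound for covers with fixed branch locus. That bound was proved by Javanpeykar~\cite{Ja}, and the algorithm they had in view was found by Saxena and Venkatesh~\cite{SV}. Upper bounds for $\omega^2$ in terms of the bad places were known for special curves, such as cyclic covers of the line~\cite{JvK}, and they are far from linear. The use of Vojta's conjecture on subvarieties of a moduli space goes back to Vojta~\cite{Vo87} and to Abramovich and V\'arilly-Alvarado~\cite{AV}. Arakelov inequalities over bases of higher dimension, as in~\cite{LTZ}, lead one to expect that this route gives Theorem~\ref{arakelov}, and Theorem~\ref{main} with $2g-2$ at every bad place.

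That route does not give the term $3\rho_v$, nor~\eqref{parshin}. Let $\cZ\subset\Mbar_g$ be the Zariski closure of a sequence of counterexamples. One would need $(2g-2)K_\cZ+3\delta-\kappa$ to be pseudo-effective. For $\cZ=\Mbar_4$ this class is $66\lambda-8\delta$, and it has degree $-8$ on a general pencil of curves of type $(3,3)$ on a quadric. Also, one cannot pass to level structures, since that ramifies $K$ at the bad places.

We work on the stack, and replace $K_\cZ$ by the positive part of an orbifold cotangent bundle. Slopes are measured by the heights of the counterexamples, and the orbifold weights record how they meet the boundary. We bound the degree of this positive part from below by Miyaoka's method and convex duality on a flag bundle. We bound it from above by showing that it comes from a fibration, and applying Vojta's inequality on the base. The outcome is a general statement, Theorem~\ref{transfer}. The last section treats consequences, optimality and unbounded degree.

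\section{Preliminaries}

By a \emph{stack} we mean an integral proper Deligne--Mumford stack over $\Qbar\subset\cc$ with projective coarse space. A multiple of any line bundle $L$ descends to the coarse space, so $L$ has an absolute logarithmic height $h_L$, defined up to~$O(1)$. For a number field $K\subset\Qbar$ put
\[
d(K)=\frac{\log|\Delta_K|}{[K:\qq]}\,,\qquad \ell_v=\frac{\log q_v}{[K:\qq]}\,.
\]
We choose proper models of our stacks, divisors and morphisms over $O_k[1/N]$, for a number field $k$ and an integer~$N$. An \emph{integral point} over $K\supset k$ is a point $P$ of the model with values in $O_K[1/N]$. From now on $v$ runs over the finite places not dividing~$N$. If $D$ is an effective Cartier divisor not containing $P_K$, then $P^*D$ has a multiplicity $D_v(P)$ at~$v$. It is a non-negative \emph{integer}, also on a stack, and
\begin{equation}\label{count}
\sum_v D_v(P)\,\ell_v\leq h_D(P)+O(1)\,.
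\end{equation}
If $\cZ'\to\cZ$ is a projective (in particular representable) morphism of models, then a lift of $P_K$ to $\cZ'$ extends to an integral point, by the valuative criterion.

\begin{thm}[Vojta's inequality]\label{vojta}
Let $Y$ be a smooth projective variety over $k$, let $D$ be a simple normal crossings divisor and $A$ an ample line bundle on~$Y$, and let $r$ and $\eps>0$ be given. There is a proper closed subset of $Y$, containing $D$, such that all $Q\in Y(K)$ outside it, with $[K:\qq]\leq r$, satisfy:
\[
h_{\omega_Y(D)}(Q)\leq d(K)+\sum_{D_v(Q)>0}\ell_v+\eps\,h_A(Q)+O(1)\,.
\]
\end{thm}

This is \cite[Conjecture~2.3]{Vo98} and \cite[Theorem~A]{OAI}; it is restated in \cite[Theorem~2.2]{Cond} and \cite[Appendix~A]{TTT}. It is usually written with $K=k(Q)$. The right-hand side does not decrease when $K$ is enlarged, because a place with ramification index $e$ occurs at least $e-1$ times in the different.

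Next we need slopes. Let $\cZ$ be a smooth stack. Its coarse space $Z_c$ is normal and $\qq$-factorial. A \emph{movable class} is a linear form $\alpha$ on $N^1(Z_c)_{\mathbb R}$ that is non-negative on effective divisors. We only consider torsion-free sheaves $\cE$ on which the generic stabiliser acts trivially, as it does on~$\Omega_\cZ$. Put $\deg\cE=\alpha(\det\cE)$, and define the slopes $\mu_{\max}$ and $\mu_{\min}$ as usual. Let $\deg^+\cE\geq0$ be the largest degree of a subsheaf of $\cE$, the zero sheaf included.

\begin{lem}\label{slopes}
(i) Harder--Narasimhan filtrations exist, and $\mu_{\max}$ and $\mu_{\min}$ are additive on tensor products modulo torsion. Moreover $\mu_{\max}(\bigwedge^a\cE)\leq\deg^+\cE$ for all~$a$.\\
(ii) There are a smooth projective variety $Z$, a generically finite surjection $\pi\colon Z\to\cZ$ and a movable class on $Z$ such that $\pi^*$ preserves degrees and Harder--Narasimhan slopes.
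\end{lem}

\begin{proof}
On a smooth projective variety the first sentence of (i) is proved in~\cite{GKP}. The stack $\cZ$ has a finite cover by a variety \cite[Th\'eor\`eme~16.6]{LMB}. Take the Galois closure of its function field over that of $Z_c$, with group~$G$. Let $Z$ be a smooth projective $G$-equivariant model of it that dominates the cover. Give a divisor $D$ on $Z$ the degree $\alpha(D_c)/\#G$, where $D_c$ is its push-forward to~$Z_c$. This is a $G$-invariant movable class that extends $\alpha$ and vanishes on contracted divisors.

As the generic stabiliser acts trivially, $G$ acts on $\pi^*\cE$ modulo torsion. The Harder--Narasimhan filtration of this sheaf is unique. So it is defined over $\Qbar$ and $G$-invariant, and generically it comes from a filtration of $\cE$ by saturated subsheaves. These are subbundles in codimension one, so their pull-backs are saturated along every divisor that is not contracted. This gives (ii), and the first sentence of~(i).

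Let $\cE_i$ be the Harder--Narasimhan quotients of $\cE$, with slopes~$\mu_i$. In codimension one, $\bigwedge^a\cE$ has a filtration with quotients $\bigotimes_i\bigwedge^{a_i}\cE_i$. Each has $\mu_{\max}\leq\sum a_i\mu_i\leq\deg^+\cE$.
\end{proof}

For varieties the next lemma is due to Campana and P\u{a}un~\cite{CP}, after Bogomolov--McQuillan and Bost. We repeat their argument, to see that it applies to stacks.

\begin{lem}\label{algebraic}
Let $\cF\subset T_\cZ$ be saturated and closed under the Lie bracket, with $\mu_{\min}(\cF)>0$. Then there is a dominant rational map $\phi$ from $\cZ$ to a variety such that $\cF=\ker d\phi$ generically.
\end{lem}

\begin{proof}
Let $n=\dim\cZ$ and $e=\rk\cF$, and let $A$ be ample on~$Z_c$. Let $U\subset\cZ$ be the open substack where $\cF$ is a subbundle; its complement has codimension at least two. \'Etale locally on $U$, the pairs of points on a common leaf form a smooth formal subscheme of $U\times U$ along the diagonal. In it the diagonal has normal bundle~$\cF$. Let $\Gamma\subset Z_c\times Z_c$ be the Zariski closure of its image.

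Filter the sections of $(A\boxtimes A)^l$ on $\Gamma$ by the order of vanishing of their expansions along the diagonal. Taking leading terms gives:
\[
h^0\bigl(\Gamma,(A\boxtimes A)^l\bigr)\leq\sum_{m\geq0}h^0\bigl(U,A^{2l}\otimes\Sym^m\cF^\vee\bigr)\,.
\]
By Lemma~\ref{slopes} the terms with $m\,\mu_{\min}(\cF)>2l\,\alpha(A)$ vanish. For some $a$, the sheaf $\cF^\vee$ embeds in $(A^a)^{\oplus e}$. Hence each of the $O(l)$ other terms is $O(l^{n+e-1})$, and $\dim\Gamma\leq n+e$. So the Zariski closure of a general leaf has dimension~$e$. Let $\phi$ send a general point to the Chow point of the closure of its leaf.
\end{proof}

The following is a form of Miyaoka's inequality. The proof by Higgs sheaves follows Langer~\cite{La}.

\begin{lem}\label{miyaoka}
Let $S$ be a smooth projective complex surface, $D$ a simple normal crossings divisor, $W$ a vector bundle and $\theta\colon W\to\Omega_S(\log D)$ a morphism. Suppose that $H=c_1(W)$ is nef and $H^2>0$, and take degrees with respect to~$H$. Suppose that all torsion-free quotients of $W$ have degree $\geq0$, and all subsheaves of $\ker\theta$ have degree $\leq0$. Then $c_1(W)^2\leq3c_2(W)$.
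\end{lem}

\begin{proof}
We must show that $2\ch_2(W)\leq H^2/3$. Let $\cK$ be a torsion-free Higgs sheaf with logarithmic poles along~$D$. Suppose that its Higgs subsheaves have slope at most $a$, and its torsion-free quotients have slope at least~$0$. We claim that:
\begin{equation}\label{bog}
2\ch_2(\cK)\cdot H^2\leq a\deg\cK\,.
\end{equation}
Take the Harder--Narasimhan filtration of the Higgs sheaf $\cK$ for $H_t=H+tA$, with $A$ ample and $t>0$ small. The slopes $\mu_i$ of its quotients $\cK_i$ lie between $-O(t)$ and $a+O(t)$. Bogomolov's inequality for semistable logarithmic Higgs sheaves \cite{Mo,La} and the Hodge index theorem give
\[
2\ch_2(\cK_i)\leq c_1(\cK_i)^2/\rk\cK_i\leq\rk\cK_i\cdot\mu_i^2/H_t^2\,.
\]
As $\mu_i^2\leq a\mu_i+O(t)$, summing and letting $t\to0$ gives~\eqref{bog}.

Suppose first that all rank one subsheaves of $W$ have degree at most $\frac23H^2$. Give $\cK=W\oplus O_S$ the Higgs field that is $\theta\colon W\to O_S\otimes\Omega_S(\log D)$ on $W$ and zero on~$O_S$. A saturated Higgs subsheaf either lies in $\ker\theta\oplus O_S$, and has degree $\leq0$, or is of the form $F\oplus O_S$ with $F\neq 0$. We have $\deg F\leq H^2$, and $\deg F\leq\frac23H^2$ if $F$ has rank one. So \eqref{bog} applies with $a=H^2/3$ and gives the result.

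Otherwise there is a saturated line bundle $F\subset W$ of degree greater than $\frac23H^2$. It is not killed by $\theta$, so it is not big, by the Bogomolov--Sommese vanishing theorem. As $F\cdot H>0$, Riemann--Roch gives $F^2\leq0$. Apply \eqref{bog} to $W/F$, with zero Higgs field and $a=\deg(W/F)<H^2/3$. We get $2\ch_2(W)=F^2+2\ch_2(W/F)\leq H^2/9$.
\end{proof}

Finally we compare $\omega^2$ with a Weil height. On $\Mbar_g$ let $\lambda$ be the Hodge class and $\delta$ the boundary. The class $\kappa=12\lambda-\delta$ is ample, and we normalise $h_\kappa\geq1$.

\begin{lem}\label{compare}
For a stable curve $X$ over $O_K$ with smooth generic fibre we have $\omega^2/[K:\qq]\leq(1+\eps)h_\kappa(X)+c(g,\eps)$.
\end{lem}

\begin{proof}
The Noether formula \cite{Fa84,MB89} reads:
\begin{equation}\label{noether}
\omega^2=12[K:\qq]\,h_F(X)-\sum_v\delta_v\log q_v-\sum_\sigma\delta_F(X_\sigma)+O([K:\qq])\,.
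\end{equation}
The Hodge metric has logarithmic singularities, so $h_F=h_\lambda+O(1+\log h_\kappa)$ by~\cite{Fa83}. Let $G=-\log\|1\|\geq0$, for a continuous metric on~$O(\delta)$. As $h_\delta=O(h_\kappa)$, it suffices to show that $\delta_F\geq(1-\eps)G-c(g,\eps)$ on $\cM_g(\cc)$.

Let $Z(s)$ be the Selberg zeta function. Jorgenson and Kramer~\cite{JK09} write $\delta_F+6\log Z'(1)$ as a sum of three terms: a non-negative Dirichlet integral, a constant depending on~$g$, and a positive multiple of the constant term of $Z'/Z$ at~$s=1$. That constant term is bounded from below in terms of~$g$ by~\cite{JK01}. Hence $\delta_F\geq-6\log Z'(1)-c(g)$. Let $l$ run over the lengths of the short closed geodesics. By Wolpert \cite{Wo87,Wo90} we have
\[
-6\log Z'(1)\geq\sum2\pi^2/l-O\Bigl(1+\sum|\log l|\Bigr)\,,
\]
and $\sum2\pi^2/l$ is asymptotic to $G$ at the boundary.
\end{proof}

\section{From complex curves to number fields}

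Let $\cM$ be a smooth stack, $\cD$ a normal crossings divisor, $L$ a $\qq$-line bundle and $h\geq1$ an ample height. Fix a smooth proper model on which $\cD$ has relative normal crossings. Let $P$ be an integral point with $P_K\notin\cD$. For a geometric branch $x$ of $\cD$ at the reduction of $P$ at $v$, let $n_x$ be the valuation at $P$ of a local equation $\tau_x$ of~$x$. Put $\rho_v(P)=\sum_x1/n_x$.

A \emph{test datum} consists of:
\begin{itemize}
\item a connected smooth projective complex curve $C$ and a morphism $f\colon C\to\cM_\cc$ whose image is not contained in~$\cD$;
\item a nef vector bundle $V$ on $C$ and a finite set $B\supset f^{-1}\cD$;
\item a factorisation $f^*\Omega_\cM\xrightarrow{\ \iota\ }V\to\Omega_C(\log B)$ of the differential of~$f$.
\end{itemize}
Let $x$ run over the branches of $\cD$ at $f(y)$, for all $y\in C$. Let $n_x$ be the order of $\tau_x$ at~$y$, and $a_x\geq0$ the order of the pole at $y$ of the rational section $\iota(\dlog\tau_x)$ of~$V$. The \emph{defect} of the datum is
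\[
\dfc(V)=\sum_x a_x^2/n_x\,.
\]
For example, if $V=\Omega_C$ then all $a_x$ are~$1$, and if $V=\Omega_C(\log B)$ they are~$0$.

\begin{thm}\label{transfer}
Let $b$ be a positive rational number or $\infty$, with $\infty\cdot0=0$. Suppose that every test datum satisfies $\deg f^*L\leq\deg V+b\dfc(V)$. Then, for all $r$ and $\eps>0$, all integral points $P$ with $P_K\notin\cD$ and $[K:\qq]\leq r$ satisfy:
\[
h_L(P)\leq d(K)+\sum_v\min\bigl(1,\,b\rho_v(P)\bigr)\ell_v+\eps\,h(P)+O(1)\,.
\]
\end{thm}

The proof rests on two propositions, in the following setting. Let $\cZ$ be a smooth stack of dimension $n>0$. Let $E=\sum E_j$ be a normal crossings divisor whose irreducible components $E_j$ are smooth, with local equations~$t_j$. Let $s_j\in[0,1]$ be rational numbers. On a root stack of $\cZ$ along the $E_j$, on which the $t_j^{s_j}$ exist, let $\Omega(s)$ be the sheaf generated by the pull-back of $\Omega_\cZ$ and the forms $t_j^{s_j}\dlog t_j$. It is a vector bundle and, omitting pull-backs,
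\[
\Omega_\cZ\subset\Omega(s)\subset\Omega_\cZ(\log E)\,.
\]
The root stack is smooth, and has the same coarse space and movable classes as~$\cZ$.

\begin{prop}\label{lower}
Let $M$ be a $\qq$-line bundle on~$\cZ$. Suppose that $\deg M|_C\leq\deg V$ whenever $C$ is a smooth projective curve mapping to the root stack, not into $E$, and $\Omega(s)|_C\to V\to\Omega_C(\log B)$ is a factorisation of the natural map, with $V$ nef and $B$ finite. Then $\alpha(M)\leq\deg^+\Omega(s)$ for every movable class~$\alpha$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{slopes}(ii) to the root stack. We write $\alpha$ also for the class on $Z$, and $V_0$ for the pull-back of~$\Omega(s)$. Let $F\to Z$ be the bundle of complete flags in~$V_0$, and $L_1,\dots,L_n$ the quotients of the tautological flag. We number them so that the direct image of $\sum u_iL_i$ is the Schur power $\mathbb S^uV_0$ if $u_1\geq\dots\geq u_n$, and is zero otherwise.

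Let $C\to F$ be a curve that does not map into~$E$. For each $i$, choose $\max(0,-L_i\cdot C)$ points of $C$, all distinct and not lying over~$E$. At each of them adjoin $e/t$ to $V_0|_C$. Here $t$ is a local parameter, and $e$ is a local section of the relevant step of the flag that generates~$L_i$. The resulting bundle $V$ has a filtration whose quotients are line bundles of degree $\max(0,L_i\cdot C)$. So $V$ is nef. It maps to $\Omega_C(\log B)$ for some $B$, since we have only added simple poles. Hence
\begin{equation}\label{flag}
M\cdot\beta\leq\sum_i\max(0,L_i\cdot\beta)
\end{equation}
for $\beta=[C]$. The rays spanned by irreducible curves that move in a covering family are dense in the dual of the pseudo-effective cone of~$F$. This is the refinement of \cite{BDPP} due to Lehmann and Xiao~\cite{LX}. So \eqref{flag} holds for every $\beta$ in that dual cone.

Therefore no linear form separates the pseudo-effective cone from the compact convex set of classes $\sum y_iL_i-M$ with $y\in[0,1]^n$. So one of these classes is pseudo-effective. Choose a line bundle $A$ on $Z$ such that $\sum(n+1-i)L_i+A$ is ample on~$F$, and a rational $\eta>0$. After adding $\eta$ times this ample class we have a big class, and we may take $y$ rational. A multiple of this class has a section. So there is a non-zero map
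\[
O_Z\bigl(m(M-\eta A)\bigr)\to\mathbb S^uV_0\,,\qquad m(1+n\eta)\geq u_1\geq\dots\geq u_n\geq0\,.
\]
The target is a direct summand of a tensor product of $u_1$ exterior powers of~$V_0$. By Lemma~\ref{slopes} we get $\alpha(M)-\eta\,\alpha(A)\leq(1+n\eta)\deg^+\Omega(s)$. Let $\eta\to0$.
\end{proof}

Now let $(P_i)$ be a sequence of integral points of $\cZ$, over fields $K_i$ of bounded degree. Assume that it is \emph{generic}: each proper closed substack contains only finitely many~$P_i$. Let $h_i$ be the height of $P_i$ for a big line bundle, and assume that $h_i\to\infty$. Fix a non-principal ultrafilter, and write $\langle y_i\rangle$ for the limit of $y_i/h_i$ along it. On any modification of $\cZ$, every height of the $P_i$ is $O(h_i)$. It is $o(h_i)$ for a numerically trivial class, and bounded from below for an effective one. Hence
\[
\alpha(M)=\langle h_M(P_i)\rangle
\]
is a movable class.

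We will freely discard finitely many $P_i$ and enlarge $k$ and $N$, replacing $K_i$ by $K_ik$ and making $k$ unramified outside~$N$. This changes $d(K_i)$, and any sum of the $\ell_v$ with bounded coefficients, by~$O(1)$. So it does not change the limits below.

\begin{prop}\label{upper}
For each $i$ let $\Sigma_i$ be a finite set of places of~$K_i$. Let $\Sigma_{ij}$ be the set of $v\notin\Sigma_i$ at which $P_i$ meets~$E_j$. Suppose that $\langle\sum_{v\in\Sigma_{ij}}\ell_v\rangle\leq s_j\,\alpha(E_j)$ for all~$j$. Then:
\[
\deg^+\Omega(s)\leq\Bigl\langle d(K_i)+\sum_{v\in\Sigma_i}\ell_v\Bigr\rangle\,.
\]
\end{prop}

\begin{proof}
Let $\cF\subset\Omega(s)^\vee$ be the part of the Harder--Narasimhan filtration with positive slopes, and let $\cG\subset\Omega(s)$ be its annihilator. Then $\deg\cG=\deg^+\Omega(s)$. We may assume that $\cG\neq0$.

\emph{Step 1: $\cG$ comes from a fibration.} Let $\cF_0\subset T_\cZ$ be the saturated subsheaf that is generically equal to~$\cF$; its pull-back contains~$\cF$. At the generic point, the Lie bracket induces a linear map $\bigwedge^2\cF\to\Omega(s)^\vee/\cF$. We claim that this map is regular in codimension one. Away from $E$ this is clear. Along $E_j$ it suffices to find a basis $(\xi_a)$ of $\cF_0$ whose brackets are tangent to $E_j$, since such vector fields lie in~$\Omega(s)^\vee$. If $\cF_0$ is tangent to $E_j$, any basis will do. If not, take a basis with $\xi_1t_j=1$ and $\xi_at_j=0$ for $a>1$; then all brackets kill~$t_j$.

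The source of our map has $\mu_{\min}>0$ and the target has $\mu_{\max}\leq0$, so the map vanishes. Thus $\cF_0$ is closed under the bracket, and $\mu_{\min}(\cF_0)\geq\mu_{\min}(\cF)>0$. Lemma~\ref{algebraic} gives a dominant rational map $\phi$ from $\cZ$ to a projective variety $Y$, with $\cG=\phi^*\Omega_Y$ generically. If $\cF=0$ we take $Y=Z_c$.

\emph{Step 2: three determinants.} Let $\cG_0$ and $\cG_{\log}$ be the saturations of $\phi^*\Omega_Y$ in $\Omega_\cZ$ and in $\Omega_\cZ(\log E)$. Let $I$ be the set of $j$ such that the residue along $E_j$ is non-zero on~$\cG_{\log}$. For $j\notin I$, the sheaves $\cG_0$, $\cG$ and $\cG_{\log}$ agree at the generic point of~$E_j$. For $j\in I$, take there a basis of $\cG_{\log}$ whose first element has residue $1$ and whose other elements have residue~$0$. Multiplying the first element by $t_j$ gives a basis of $\cG_0$, and multiplying it by $t_j^{s_j}$ gives a basis of~$\cG$. Hence:
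\begin{equation}\label{dets}
\det\cG_0=\det\cG_{\log}-\sum_{j\in I}E_j\,,\qquad\det\cG=\det\cG_{\log}-\sum_{j\in I}s_jE_j\,.
\end{equation}

\emph{Step 3: a ramification divisor.} Let $\cZ'$ be the normalisation of the closure of the graph of $\phi$ in $\cZ\times Y$. It has a projective morphism $\psi$ to $\cZ$ and a morphism $\phi$ to~$Y$. By flattening, we can modify $Y$ so that $\phi$ is equidimensional, and remains so after further modifications of~$Y$. Then the image of a prime divisor of $\cZ'$ is either $Y$ or a divisor; in the second case we call it vertical. Only finitely many vertical prime divisors are multiple or lie in $\psi^{-1}E$. Modifying $Y$ again, we may assume that $Y$ is smooth, and that all of these lie over a simple normal crossings divisor~$D$.

The line bundles $\phi^*\omega_Y(D)$ and $\psi^*\det\cG_{\log}$ have the same generic fibre. So their difference
\[
R=\phi^*\omega_Y(D)-\psi^*\det\cG_{\log}
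\]
is a Cartier divisor on~$\cZ'$. We claim that $R$ is effective, and that
\begin{equation}\label{support}
\phi^{-1}D\subset\operatorname{Supp}\Bigl(R+\sum_{j\in I}\psi^*E_j\Bigr)\,.
\end{equation}
As $\cZ'$ is normal, we may check this at the generic point of a prime divisor~$\Gamma$. In suitable \'etale coordinates $t,z_1,z_2,\dots$, with $\Gamma=\{t=0\}$ and $e=\dim Y$, a generator of $\phi^*\omega_Y(D)$ is:
\begin{itemize}
\item $dz_1\wedge\dots\wedge dz_e$, if $\Gamma$ is not vertical;
\item $dt\wedge dz_1\wedge\dots\wedge dz_{e-1}$, if $\Gamma$ is vertical and not over $D$, in which case $\Gamma\not\subset\psi^{-1}E$;
\item $\dlog t\wedge dz_1\wedge\dots\wedge dz_{e-1}$, if $\Gamma$ lies over~$D$.
\end{itemize}
A generator of $\psi^*\det\cG_{\log}$ is a form with at most a logarithmic pole along $\Gamma$, and with no pole unless $\Gamma\subset\psi^{-1}E$. So in each case it is a regular multiple of the form listed, and $R\geq0$. A generator of $\psi^*\det\cG_0$ is a regular form, so in the third case it is divisible by $t$ times the form listed. With \eqref{dets} this gives~\eqref{support}.

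\emph{Step 4: counting places.} We argue as Elkies does for a Belyi map~\cite{El}. Enlarge $k$ and $N$ so that all of the above holds on the models. The $P_i$ lift to integral points of~$\cZ'$. Suppose that $\phi(P_i)$ meets $D$ at~$v$. By \eqref{support}, either $R_v(P_i)\geq1$, or $v\in\Sigma_i$, or $v\in\Sigma_{ij}$ for some $j\in I$. The sequence $\phi(P_i)$ is generic in~$Y$. So Theorem~\ref{vojta}, for every $\eps>0$, and \eqref{count} give:
\[
\bigl\langle h_{\omega_Y(D)}(\phi(P_i))\bigr\rangle\leq\Bigl\langle d(K_i)+\sum_{v\in\Sigma_i}\ell_v\Bigr\rangle+\langle h_R(P_i)\rangle+\sum_{j\in I}s_j\,\alpha(E_j)\,.
\]
By the definition of $R$ and by \eqref{dets}, this is the required bound for $\deg\cG$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
Write $\Phi(P)=d(K)+\sum_v\min(1,b\rho_v(P))\ell_v$, which is non-negative. Suppose that the theorem fails. Then there are $P_i$ of bounded degree such that $h_L(P_i)-\Phi(P_i)-\eps h(P_i)\to\infty$. Hence $h_i=h(P_i)\to\infty$. Take a minimal closed substack that contains infinitely many~$P_i$. It is integral of positive dimension, and after passing to a subsequence the $P_i$ are generic in it. Resolve it by blow-ups, so that the reduced inverse image $E'$ of $\cD$ has normal crossings and smooth components.

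Fix an integer $m>0$. We blow up crossings further, to get a smooth stack $\cZ$ on which the reduced inverse image of $\cD$ is $E=\sum E_j$. Let $w_j$ be the multiplicity of $E_j$ in the pull-back of~$E'$. Blowing up a component of $E_j\cap E_l$ with $w_j+w_l$ minimal removes that component, and creates only crossings with a larger sum. So we can arrange that $w_j+w_l\geq m$ at every crossing. The $P_i$ lift to integral points of $\cZ$ and define a movable class $\alpha$, with
\begin{equation}\label{contra}
\alpha(L)\geq\langle\Phi(P_i)\rangle+\eps\,.
\end{equation}
The number $\alpha(E')$ does not depend on~$m$.

Locally on $\cZ$, each $\tau_x$ is a unit times $\prod_jt_j^{m_{jx}}$. At a point of $E_j$ put $\rho_j=\sum_{m_{jx}>0}1/m_{jx}$. This is locally constant along $E_j$, hence constant. Let $s_j\in[0,1]$ be rational. A factorisation as in Proposition~\ref{lower} gives a test datum for~$\cM$. Consider a point of $C$ at which the $t_j$ have orders~$e_j$, and a branch~$x$. As $t_j^{s_j}\dlog t_j$ lies in $\Omega(s)$, we have $a_x\leq s_je_j$ for some $j$ with $m_{jx}e_j>0$. Also $n_x\geq m_{jx}e_j$. So $a_x^2/n_x\leq s_j^2e_j/m_{jx}$, and summing gives:
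\begin{equation}\label{defect}
\dfc(V)\leq\sum_js_j^2\rho_j\,(E_j\cdot C)\,.
\end{equation}
Therefore Proposition~\ref{lower} applies to $M=L-b\sum_js_j^2\rho_jE_j$, provided that $b$ is finite or all $s_j$ are zero.

We now choose the~$s_j$. Let $\Sigma_i$ be the set of places at which $b\rho_v(P_i)\geq1$ or at which $P_i$ meets two components of~$E$. At a place of the second kind $E'_v(P_i)\geq m$. So \eqref{count} gives:
\begin{equation}\label{split}
\Bigl\langle d(K_i)+\sum_{v\in\Sigma_i}\ell_v\Bigr\rangle+b\,\Bigl\langle\sum_{v\notin\Sigma_i}\rho_v(P_i)\ell_v\Bigr\rangle\leq\langle\Phi(P_i)\rangle+\frac{\alpha(E')}m\,.
\end{equation}
For fixed $i$ the sets $\Sigma_{ij}$ are disjoint, and for $v\in\Sigma_{ij}$ we have $\rho_v(P_i)=\rho_j/(E_j)_v(P_i)$. Put $\nu_j=\langle\sum_{v\in\Sigma_{ij}}\ell_v\rangle$. By \eqref{count} and the Cauchy--Schwarz inequality:
\[
\nu_j\leq\alpha(E_j)\,,\qquad\rho_j\nu_j^2\leq\alpha(E_j)\,\Bigl\langle\sum_{v\in\Sigma_{ij}}\rho_v(P_i)\ell_v\Bigr\rangle\,.
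\]
If $\nu_j=0$ put $s_j=0$; when $b=\infty$ this is the case for all~$j$. Otherwise let $s_j$ be a rational number in $[\nu_j/\alpha(E_j),1]$. Taking these close to their lower bounds, we get:
\begin{equation}\label{weights}
b\sum_js_j^2\rho_j\,\alpha(E_j)\leq b\,\Bigl\langle\sum_{v\notin\Sigma_i}\rho_v(P_i)\ell_v\Bigr\rangle+\frac1m\,.
\end{equation}
Propositions~\ref{lower} and~\ref{upper} give
\[
\alpha(M)\leq\deg^+\Omega(s)\leq\Bigl\langle d(K_i)+\sum_{v\in\Sigma_i}\ell_v\Bigr\rangle\,.
\]
With \eqref{split} and \eqref{weights} we find $\alpha(L)\leq\langle\Phi(P_i)\rangle+(\alpha(E')+1)/m$. For large $m$ this contradicts~\eqref{contra}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Take $\cM=\Mbar_g$, with $\cD$ its boundary. The branches of $\cD$ at a stable curve correspond to its nodes, and near a node the universal curve $\mathcal C$ is given by $u_1u_2=\tau_x$. So $\rho_v$ has the same meaning as in the introduction. We have to extend \eqref{geom} from $\Omega_C$ to an arbitrary test datum.

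\begin{prop}\label{bmy}
Every test datum for $\Mbar_g$ satisfies $\deg f^*\kappa\leq(2g-2)\deg V+3\dfc(V)$.
\end{prop}

\begin{proof}
We may assume that $\deg f^*\kappa>0$. Let $V'$ be the kernel of $V\to\Omega_C(\log B)$. Divide $V$ by a subbundle of $V'$ of largest degree, possibly zero. This keeps $V$ nef, and increases neither its degree nor the defect. So we may assume that $V'$ has no subsheaf of positive degree. Then the dual of $V'$ is nef.

Let $p\colon S\to C$ be the stable curve given by $f$, and $\omega$ its relative dualising sheaf. At a node $x$ write $n=n_x$ and $a=a_x$, and choose a local parameter $t$ on $C$ with $\tau_x=t^n$. We regard $S$ as a smooth orbifold. Its chart at $x$ has coordinates $w_1,w_2$, with $u_i=w_i^n$ and $t=w_1w_2$, and a group of order~$n$.

Away from the nodes we have the exact sequence
\[
0\to p^*f^*\Omega_\cM\to\Omega_{\mathcal C}|_S\to\omega\to0\,.
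\]
Its push-out along $\iota$ is an extension $W$ of $\omega$ by~$p^*V$. The maps from $\Omega_{\mathcal C}|_S$ and from $p^*V$ to $\Omega_S(\log p^{-1}B)$ agree on $p^*f^*\Omega_\cM$. So they induce $\theta\colon W\to\Omega_S(\log p^{-1}B)$, and $\ker\theta=p^*V'$. Taking reflexive hulls, $W$ extends to a vector bundle on the orbifold, and $\theta$ extends with it.

We compute $W$ in the chart at~$x$. Put $\zeta=\iota(\dlog\tau_x)$; in $W$ we have $\zeta=\dlog u_1+\dlog u_2$. Where $w_i\neq0$, the bundle $W$ is generated by $V$ and $\dlog u_i$. If $a=0$, then a basis of $V$ together with $\dlog u_1$ is a basis of~$W$. If $a>0$, choose a basis $e_1,e_2,\dots$ of $V$ with $e_1=t^a\zeta$. The relation
\[
e_1=w_2^a\cdot w_1^a\dlog u_1+w_1^a\cdot w_2^a\dlog u_2
\]
shows that $w_1^a\dlog u_1,\ w_2^a\dlog u_2,\ e_2,\dots$ is a basis of $W$ away from the origin, and hence everywhere. So we have an exact sequence
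\[
0\to p^*V\to W\to\omega\otimes J\to0\,,
\]
where the ideal $J$ equals $(w_1^a,w_2^a)$ at~$x$. Its orbifold colength at $x$ is $a^2/n$. Hence:
\[
c_1(W)^2=\deg f^*\kappa+2(2g-2)\deg V\,,\qquad c_2(W)=(2g-2)\deg V+\dfc(V)\,.
\]
The proposition is thus the inequality $c_1(W)^2\leq3c_2(W)$.

Pull $W$ and $\theta$ back to a smooth projective surface that is generically finite over the orbifold, and on which the inverse image of $B$ has simple normal crossings support. We check the hypotheses of Lemma~\ref{miyaoka} there. By Arakelov's theorem $\omega$ is nef, so $H=c_1(W)$ is nef, and $H^2>0$. Curves over the nodes have $H$-degree zero, so we may ignore them in computing degrees. In a torsion-free quotient of $W$, the image of the nef bundle $p^*V$ has degree $\geq0$. The cokernel of this image is a quotient of $\omega$, so it has degree $\geq0$ too. A subsheaf of $\ker\theta=p^*V'$ has degree $\leq0$, because the dual of $V'$ is nef. So the lemma applies.
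\end{proof}

Now apply Theorem~\ref{transfer} with $L=\kappa/(2g-2)$, $b=3/(2g-2)$ and $h=h_\kappa$, using the model $\Mbar_g$ over~$\mathbb Z$. A stable curve $X$ over $O_K$ is an integral point. For every $\eps>0$ we obtain:
\[
(1-\eps)\,h_\kappa(X)\leq(2g-2)\,d(K)+\sum_v\min(2g-2,\,3\rho_v)\,\ell_v+O(1)\,.
\]
Together with Lemma~\ref{compare}, this proves Theorem~\ref{main}.\hfill$\square$

\medskip
We record a geometric by-product, which does not use Theorem~\ref{vojta}. Consider a stable curve over a smooth projective variety $Z$, whose singular fibres lie exactly over a simple normal crossings divisor $\sum E_j$. Propositions~\ref{lower} and~\ref{bmy}, and \eqref{defect} with all $s_j=1$, give for every movable class~$\alpha$:
\[
\alpha(\kappa)\leq(2g-2)\deg^+\Omega_Z+3\sum_j\rho_j\,\alpha(E_j)\,.
\]

\section{Proof of Theorem \ref{arakelov}}

It costs nothing to treat all weights. Let $\cM$ be a smooth projective variety and $\cD$ a simple normal crossings divisor. Suppose given a polarised variation of Hodge structure of weight $w$ on $(\cM-\cD)_\cc$, with unipotent local monodromy. Let $\cH^p$ be the Hodge bundles of its canonical extension, and put
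\[
\Lambda=\sum_p\Bigl(p-\frac w2\Bigr)c_1(\cH^p)\,,\qquad\gamma=\sum_p\Bigl(p-\frac w2\Bigr)^2\rk\cH^p\,.
\]
For $V=\Omega_C(\log B)$, bounds of the following type are due to Deligne, Peters and Jost--Zuo.

\begin{prop}\label{hodge}
Every test datum with zero defect satisfies $\deg f^*\Lambda\leq\gamma\deg V$.
\end{prop}

\begin{proof}
We pull everything back to~$C$. The logarithmic Higgs bundle $\bigoplus\cH^p$ is semistable of degree zero~\cite{Si}. As the defect is zero, $\iota$ extends to $f^*\Omega_\cM(\log\cD)$. So the Higgs field factors through maps $\cH^p\to\cH^{p-1}\otimes V$.

Put $e=\deg V$. As $V$ is nef, $\mu_{\max}(V)\leq e$. Let $\cH^p_{\geq a}$ be the part of the Harder--Narasimhan filtration with slopes at least~$a$. For reasons of slope it is mapped into $\cH^{p-1}_{\geq a-e}\otimes V$. So for every real $a$ the bundle $\bigoplus_p\cH^p_{\geq a+(p-w/2)e}$ is a Higgs subbundle, and has degree $\leq0$.

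List the slopes of all the $\cH^p$, with multiplicities, as~$\mu_i$, and let $y_i$ be the corresponding values of $p-w/2$. We have shown that the sum of the $\mu_i$ with $\mu_i-y_ie\geq a$ is at most~$0$. Integrate over $a$, using $\sum\mu_i=0$. This gives $\sum\mu_i(\mu_i-y_ie)\leq0$, that is, $\sum\mu_i^2\leq e\deg f^*\Lambda$. By the Cauchy--Schwarz inequality:
\[
(\deg f^*\Lambda)^2=\Bigl(\sum y_i\mu_i\Bigr)^2\leq\gamma\sum\mu_i^2\leq\gamma\,e\deg f^*\Lambda\,.\qedhere
\]
\end{proof}

We turn to Theorem~\ref{arakelov}. Replacing $A$ by $(A\times A^\vee)^4$ multiplies both $g$ and $h_F$ by~$8$, and does not change the bad places. So by Zarhin's trick we may assume that $A$ is principally polarised. Let $\cM$ be a smooth projective toroidal compactification of the moduli space with symplectic level $3$ structure, with simple normal crossings boundary~$\cD$; see~\cite{FC}. For the first cohomology of the universal family, $\Lambda$ is the Hodge class $\lambda$, and $\gamma=g/2$. By Proposition~\ref{hodge}, Theorem~\ref{transfer} applies with $L=2\lambda/g$ and $b=\infty$.

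The field $K'=K(A[3])$ has bounded degree, and $A$ gives a point $P\in\cM(K')$. It meets $\cD$ only at places over bad places of~$A$. Outside a set of primes depending only on $g$, the extension $K'/K$ is tame, and it is unramified at the good places. At the primes in that set, the different is bounded in terms of $[K':\qq]$. Hence:
\[
d(K')+\sum_{\cD_{v'}(P)>0}\ell_{v'}\leq d(K)+\sum_{v\ \mathrm{bad}}\ell_v+O(1)\,,
\]
and therefore
\[
h_\lambda(P)\leq\frac g2\Bigl(d(K)+\sum_{v\ \mathrm{bad}}\ell_v\Bigr)+\eps\,h(P)+O(1)\,.
\]
The class $\lambda$ is ample on the minimal compactification, which contains $\cM-\cD$ as an open subset. So we can normalise $h_\lambda\geq1$, and then $h=O(h_\lambda)$ on $\cM-\cD$. Finally $h_F(A)=h_\lambda(P)+O(1+\log h_\lambda(P))$ by~\cite{Fa83}. As $\eps$ is arbitrary, Theorem~\ref{arakelov} follows.\hfill$\square$

\section{Consequences and a conjecture}

Szpiro's conjectures on discriminants and on small points~\cite{Sz} follow for all curves, again in bounded degree and with an ineffective constant.

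\begin{cor}
Let $X$ be as in Theorem~\ref{main}, and put $\mathcal N=\log|\Delta_K|+\sum_{\delta_v>0}\log q_v$. With $c=c(g,r,\eps)$ we have:\\
(i) $\sum_v\delta_v\log q_v\leq(6g+\eps)\mathcal N+c$;\\
(ii) infinitely many points of $X(\Qbar)$ have height at most $(1+\eps)\mathcal N/[K:\qq]+c$ with respect to the Arakelov dualising sheaf.
\end{cor}

\begin{proof}
By Faltings~\cite{Fa84}, $\omega^2$ and the heights of all points are non-negative. For (i), apply Theorem~\ref{arakelov} to the Jacobian, and use \eqref{noether} and the lower bound for~$\delta_F$. For (ii), Zhang's theorem on successive minima~\cite{Zh} bounds the essential minimum of the height by $\omega^2/((2g-2)[K:\qq])$. Now apply Theorem~\ref{main}.
\end{proof}

Theorem~\ref{arakelov} is false with $\eps=0$, for every~$g$. Indeed, Masser~\cite{Ma} constructs semistable elliptic curves over $\qq$ for which the discriminant divided by the sixth power of the conductor is unbounded, and one can take their $g$-th powers.

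The coefficient $3$ in \eqref{parshin} cannot be lowered for $g=19$. The Albanese map of the Cartwright--Steger surface is a stable curve of genus $19$ over an elliptic curve~\cite{KY}. It is defined over a number field, and has $\deg\kappa=9$ and $\deg\delta=3$. Choose an origin with smooth fibre, and a field $K$ over which that fibre has stable reduction and the base has a point of infinite order. Take multiples of this point that are close to the origin at the infinite places and at the finitely many places where the family is not stable. Their fibres have stable reduction over~$K$ and bounded $\delta_F$, and by \eqref{noether} they satisfy $\omega^2\sim3\sum_v\delta_v\log q_v\to\infty$.

The bound on $[K:\qq]$ is essential to our method: Levin~\cite{Le} has shown that Vojta's inequality does not extend to all algebraic points. On the other hand, \eqref{geom} holds whatever the gonality of~$C$. This suggests the following precise form of what remains of Parshin's question.

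\begin{conj}
Theorems~\ref{main} and~\ref{arakelov} hold for all number fields $K$, with $c$ of the form $c(g,\eps)\cdot[K:\qq]$.
\end{conj}

\end{document}
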